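# Succinct Distance Labels with Additive Error One, with Applications to Bipartite Graphs and Small Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the *1-additive distance labeling* problem. Each vertex of an unweighted, undirected graph on $n$ vertices receives a binary label, and from the labels of $u$ and $v$ alone one must return either $d(u,v)$ or $d(u,v)+1$. We show that labels of $n/4+o(n)$ bits suffice. At least $n/4-2$ bits are necessary, and the best previous upper bound was $n/2+o(n)$.

We give applications of this scheme, each optimal up to lower-order terms:

- exact distance labels of $n/4+o(n)$ bits for bipartite graphs,
- distance labels of $n/4+o(n)$ bits for general graphs with any stretch in $[2,3)$, and
- a representation of all distances of a graph, with additive error one, in $n^2/4+o(n^2)$ bits.

## 1 Introduction

Given a graph on $n$ vertices, a *distance labeling* assigns a bit string to each vertex so that the distance between two vertices can be computed from their two strings, without access to the graph. The problem goes back to Graham and Pollak [8]. Winkler's proof of their conjecture [16] gives labels of about $n\lg 3$ bits, where $\lg$ is the logarithm to base 2. Gavoille, Peleg, Pérennes and Raz [6] asked for the right label length, and Alstrup, Gavoille, Halvorsen and Petersen [2] obtained $\frac12 n\lg 3+o(n)$ bits.

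Much shorter labels are possible if a small error is allowed. A scheme is *$r$-additive* if its answer always lies between $d(u,v)$ and $d(u,v)+r$. Gawrychowski, Kosowski and Uznański [7] gave a 2-additive scheme with labels of $o(n)$ bits. For $r=1$, however, labels must have linear length, because the answers reveal adjacency in bipartite graphs.

Our interest is in the leading constant in this case. Alstrup et al. [2] gave a lower bound of $n/4$ and an upper bound of $n/2$, up to lower-order terms, for two problems:

**1-additive labeling.** Label an arbitrary graph so that distances can be recovered with additive error at most one.

**Bipartite labeling.** Label a bipartite graph so that distances can be recovered exactly.

A second 1-additive scheme with the same leading term appears in [7]. To our knowledge, the factor of two has remained open for both problems. For adjacency in bipartite graphs, $n/4+O(1)$ bits are known to suffice [3].

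### 1.1 Our results

#### 1.1.1 Labels with additive error one

We give a 1-additive scheme for all graphs with labels of at most $n/4+o(n)$ bits (Theorem 6.1). The result concerns the length of the longest label. The decoder is deterministic and is correct on every pair. We prove no bound on its running time, whereas the longer labels of [2] can be decoded in constant time.

#### 1.1.2 Applications

In a bipartite graph one extra bit per label gives the parity of every distance. Hence exact distances in bipartite graphs cost only $o(n)$ bits per vertex more than adjacency. We also obtain labels of $n/4+o(n)$ bits with stretch 2, and a 1-additive representation of a whole graph in $n^2/4+o(n^2)$ bits. The corresponding bounds from [2] are twice as large.

#### 1.1.3 Lower bounds

The known counting argument, which we recall in Section 8, shows that all these leading constants are optimal.

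### 1.2 Techniques used

Our encoding resembles the *most-significant-bit bucketing* of Raman, Raman and Rao [13], whose dictionaries and prefix sums we use. There, the leading part of a key is shared by a bucket and recovered from succinct prefix sums, so that only the remainder is paid for. Short blocks are stored as indices into a table, and prefix sums locate the indices.

Our labels have a similar form. The leading part of $d(u,x)$ is an estimate computed from a small table in the label of $u$ and a short *predictor* of $x$. What remains is at most one bit, and these bits are stored in blocks as table indices. We bucket certain vertices by their predictors, so that a vertex number gives the predictor for free. This lets the label of $v$ read the entry for a third vertex $z$ in the label of $u$.

Storing each remaining bit at one of its two endpoints can still cost about $n/2$ bits per label. Three further ideas halve this.

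1. Every vertex $x$ gets a weight $w_x\ge 1/4$. For almost every $u$, the vertices whose distance from $u$ still needs a bit have total weight at most about $n/4$. The label of $u$ spends $w_x$ bits on each such $x$.
2. If $w_u+w_v\ge1$, the two labels can afford the bit for $d(u,v)$. Otherwise, we find vertices on a shortest path that supply the answer with constant probability.
3. We use a one-sided random code. It costs less than one bit when the answer is often supplied in this way, and its entries can in turn supply answers for longer paths.

Several ingredients are borrowed. Decoding through intermediate vertices is hub labeling [4]. Random hubs for long paths are used in [1], and our distance tables and 2-additive estimates follow [7]. Kosowski, Uznański and Viennot [11] connected hub labeling with the Ruzsa–Szemerédi theorem. Inferring values from sampled neighbours goes back to Sapozhenko [15]. Our weights are related to entropy splitting [5] and proportional response [17]. The block code is rejection sampling as in [9]; see [10] for stored functions in which each key has its own distribution.

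### 1.3 Organization of the paper

Section 2 collects the building blocks. Section 3 defines the weights, and Section 4 the estimates. Section 5 shows how two labels share the remaining bit. Section 6 proves the main theorem. Section 7 gives the applications, Section 8 the lower bound, and Section 9 some open problems.

## 2 Preliminaries

Until the end of Section 6, the graph $G=(V,E)$ is connected. Let $J(u,v)$ be the set of vertices on shortest paths from $u$ to $v$, and write $x^+=\max\{x,0\}$. We fix a small $\varepsilon>0$ with $1/\varepsilon$ an integer, assume that $n$ is large in terms of $\varepsilon$, and put
$$R=\varepsilon^{-2},\qquad D=\varepsilon^{-6},\qquad \theta=(\lg n)^3/n .$$
Constants in $O(\cdot)$ are absolute. The terms $O_\varepsilon(\cdot)$ and $o(\cdot)$ may depend on $\varepsilon$.

### 2.1 Prefix sums and distance tables

Let $\mathcal B(k,m)=\lceil\lg\binom mk\rceil$.

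**Lemma 2.1** ([13, Theorem 4.1 and Corollary 6.2]). *A $k$-element subset of $\{0,\dots,m-1\}$ can be stored in $\mathcal B(k,m)+o(k)+O(\lg\lg m)$ bits, supporting rank and select. A sequence of $k$ non-negative integers with sum $m$ can be stored in $\mathcal B(k,m+k)+o(k)$ bits, supporting prefix sums.*

The *table of $u$ on $T$* consists of the pairs $(x,d(u,x))$ for $x\in T$. The next lemma adds buckets to an encoding from [7].

**Lemma 2.2.** *Suppose we are given disjoint sets of vertices, called buckets, each of which has a common neighbour. Then $V$ can be numbered so that every bucket is an interval, and every table with at most $\eta n$ entries, $\eta\le1/2$, takes $O(\eta\lg(1/\eta)\,n+\lg n)$ bits.*

*Proof.* Treat each remaining vertex as a bucket of its own. Choose a representative in each bucket, and order the buckets by the preorder of their representatives in a spanning tree. The distances between consecutive representatives sum to at most $2n$. Every vertex is within distance 2 of its representative, so $\sum_i d(i,i+1)\le 6n$.

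Consequently, the differences between consecutive values in any table have absolute values summing to at most $6n$. Store the set $T$, the first value, and the positive and negative parts of the differences, using Lemma 2.1. □

We also need the triangle removal lemma.

**Lemma 2.3** ([14]). *For every $\eta>0$ there is a $\zeta>0$ such that any $N$-vertex graph with at most $\zeta N^3$ triangles can be made triangle-free by deleting at most $\eta N^2$ edges.*

### 2.2 Storing a random block as an index

By *divergence* we mean Kullback–Leibler divergence, in bits.

**Lemma 2.4.** *Let $z^1,z^2,\dots$ be independent uniform points of $[0,1]^b$. Let $Q$ be a product distribution whose coordinates have densities at most 8, and let $\kappa$ be its divergence from the uniform distribution. Using additional randomness, one can choose an index $I$ such that $z^I$ has distribution $Q$ and $\mathbf E(\lg I-\kappa)^+=O(b^{2/3})$.*

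*Proof.* Let $\varphi$ be the density of $Q$. Under $Q$, the variable $\lg\varphi$ has mean $\kappa$ and is a sum of $b$ independent terms with bounded second moments. Let $A=\{\lg\varphi\le\kappa+b^{2/3}\}$. By Chebyshev's inequality, $q=1-Q(A)=O(b^{-1/3})$.

Let $B$ be $A$ with probability $1-q$, and its complement otherwise. Sample from $Q$ conditioned on $B$ by rejection. The accepted index is geometric with mean $K=\sup_B\varphi/Q(B)$, so $\mathbf E(\lg I-\lg K)^+\le \mathbf E\lg(1+I/K)\le1$.

If $B=A$, then $\lg K\le\kappa+b^{2/3}+O(1)$. The other case has probability $q$, and there $\lg K\le3b+\lg(1/q)$. The bound follows. □

## 3 Dividing the space among the vertices

In this section we define the weights. For numbers $\lambda_e$ on the edges and a set $U\subseteq V$, let $\lambda(U)$ be the sum of $\lambda_e$ over the edges with both ends in $U$.

**Lemma 3.1.** *There are disjoint sets $L,C\subseteq V$, a set of "regular" edges between $L$ and $C$, weights $w_x\in[1/4,1]$ that are multiples of $\varepsilon$, and numbers $\lambda_e\ge0$ with $\lambda(V)\le n$, such that:*

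1. *$w_x\ge1/2$ for $x\notin L$.*
2. *Every $x\in L$ has at most $D$ neighbours in $L$, and at most $2/\theta$ edges to $V\setminus L$ that are not regular.*
3. *If $xc$ is regular, with $x\in L$ and $c\in C$, then $w_x+w_c\ge1$. Moreover $w_x>1/3$ unless $w_c=1$.*
4. *Every $\lambda_e$ is at most $3/D$. At each vertex of $C$, the $\lambda_e$ are at most $2\theta$ and sum to at least 1.*
5. *For every $U\subseteq V$ we have $\sum_{x\in U}w_x\le n/4+\lambda(U)+\varepsilon n$.*

*Proof.* Each vertex will give at most one unit to its neighbours, and its weight will be determined by what it receives.

First, choose $\alpha_e\in[0,\theta]$ and $\beta_e\in[0,1/D]$ to maximize $\sum_e(2\alpha_e+\beta_e)$, subject to $\sum_{e\ni x}(\alpha_e+\beta_e)\le1$ for every $x$. Let $\pi_x\ge0$ be optimal dual values for these constraints. By complementary slackness, the constraint at $x$ is tight if $\pi_x>0$, and for $e=xy$,
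$$\alpha_e<\theta\Rightarrow\pi_x+\pi_y\ge2,\qquad \alpha_e>0\Rightarrow\pi_x+\pi_y\le2,$$
$$\beta_e<1/D\Rightarrow\pi_x+\pi_y\ge1,\qquad \beta_e>0\Rightarrow\pi_x+\pi_y\le1 .$$

Put $L=\{x:\pi_x=0\}$ and $C=\{x:\pi_x\ge2\}$. Edges inside $L$ have $\beta_e=1/D$, so at most $D$ of them meet any vertex. Edges from $L$ to $V\setminus(L\cup C)$ have $\alpha_e=\theta$, so at most $1/\theta$ of them meet any vertex. At $c\in C$ all the $\beta_e$ vanish, and the $\alpha_e$ sum to 1 and are supported on edges to $L$.

Next, for $x\in L$, let $m_x$ be 1 minus the sum of $\alpha_e+\beta_e$ over the edges at $x$ that avoid $C$. On the edges between $L$ and $C$, choose $\gamma_{xc}\in[0,\theta]$ to maximize $\sum_{c\in C}\ln r_c$, subject to
$$\sum_c\gamma_{xc}\le m_x\quad(x\in L),\qquad r_c:=\sum_x\gamma_{xc}\ge1\quad(c\in C).$$
The choice $\gamma=\alpha$ is feasible. Call $xc$ regular if $\gamma_{xc}<\theta$. At most $1/\theta$ edges from $x$ to $C$ are not regular, which completes the proof of (2).

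Suppose that $xc$ is regular. Then $\sum_{c'}\gamma_{xc'}=m_x$, since otherwise we could increase $\gamma_{xc}$. Also $r_{c'}\le r_c$ whenever $\gamma_{xc'}>0$, since otherwise we could move a small amount from $\gamma_{xc'}$ to $\gamma_{xc}$.

We now define the gifts. Along an edge $e$ that avoids $C$, each end gives $\alpha_e+\beta_e$ to the other. Along an edge $xc$ between $L$ and $C$, the vertex $x$ gives $\gamma_{xc}$ and $c$ gives $\gamma_{xc}/r_c$. Nothing else is given, so every vertex gives at most 1.

Let $r_y$ be the total received by $y$; this agrees with the notation above on $C$. Let $\lambda_e$ be the sum of the two gifts along $e$. Then $\lambda(V)\le n$ and (4) holds. Let $w_y$ be $\min\{1,(1+r_y)/4\}$, rounded up to a multiple of $\varepsilon$. Outside $L$ we have $r_y\ge1$, which gives (1).

For a regular edge $xc$,
$$r_x=1-m_x+\sum_{c'}\gamma_{xc'}/r_{c'}\ \ge\ 1-m_x+m_x/r_c\ \ge\ 1/r_c .$$
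Hence $r_x+r_c\ge2$, and $r_c<3$ implies $r_x>1/3$. This gives (3).

Finally, a set $U$ receives at most $n-|U|$ from outside and $\lambda(U)$ from inside. So $\sum_{y\in U}(1+r_y)\le n+\lambda(U)$, which gives (5). □

## 4 Estimating distances from small tables

We now recover the leading part of every distance. The vertices for which this is not enough will span little $\lambda$-weight, so that Lemma 3.1(5) applies to them.

**Lemma 4.1.** *There are a set $X\subseteq V$, a predictor for each vertex, and sets $T'_u\supseteq X\cup\{u\}$ with $\sum_u|T'_u|=O(\varepsilon n^2)$, with the following properties.*

1. *The predictor of $x$ has $O_\varepsilon(\lg n)$ bits and includes $w_x$. The set $C\setminus X$ splits into $n^{o(1)}$ buckets. The vertices of a bucket have the same predictor and a common neighbour.*
2. *Let $T_u\supseteq T'_u$. From the table of $u$ on $T_u$, with $O(1)$ extra bits per entry, and from $x$ and its predictor, one can compute an integer $e_u(x)$ and classify $x$ as "settled" or "open" for $u$. Every $x\in T_u$ is settled. The error $e_u(x)-d(u,x)$ lies in $\{0,1\}$ if $x$ is settled, and in $\{0,1,2\}$ if $x$ is open.*
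3. *The sets $U_u$ of vertices open for $u$ satisfy $\sum_u\lambda(U_u)=O(\varepsilon n^2)$.*

*Proof.* We choose the predictors at random. Give each vertex $y$ independent uniform numbers $\xi_y,\xi'_y\in[0,1]$. Define two lists of neighbours of $x$, called its *witnesses*:
$$W_x=\{y:\xi_y<\lambda_{xy}/\varepsilon^4\},\qquad W'_x=\{y:\xi'_y<\lambda_{xy}/\varepsilon\}.$$
Let $H_0$ contain each vertex independently with probability $\varepsilon$. Let $H$ consist of $H_0$ and all $y$ with $\xi_y<3\varepsilon^2$ or $\xi'_y<3\varepsilon^5$. By Lemma 3.1(4), $H$ contains all witnesses. Its expected size is $O(\varepsilon n)$.

Let $X$ consist of the vertices with more than $\varepsilon^{-5}$ witnesses, and the vertices $c\in C$ with $W_c=\emptyset$. The expected total length of the lists is at most $4n\varepsilon^{-4}$, and $\Pr[W_c=\emptyset]\le e^{-1/\varepsilon^4}$. So $\mathbf E|X|=O(\varepsilon n)$.

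For each vertex fix $R$ *out-neighbours* among its neighbours, or all its neighbours if there are fewer. Let $B_x$ be the set reached from $x$ in at most $R$ steps to out-neighbours. Then $|B_x|=O_\varepsilon(1)$.

We claim that if $u\notin B_x$, then at least $R$ vertices $h\in B_x$ satisfy
$$d(u,h)+d(h,x)\le d(u,x)+2. \tag{1}$$
Follow a shortest path from $x$ to $u$ for as long as it steps to out-neighbours. If it makes $R$ such steps, the vertices visited satisfy (1). Otherwise it stops earlier, at a vertex that has $R$ out-neighbours, and these satisfy (1).

Put $\Pi_x=W_x$ for $x\in C$, and $\Pi_x=B_x\cap H_0$ otherwise. The predictor of $x\notin X$ consists of $w_x$, $W_x$, $W'_x$, and $\Pi_x$ with its distances from $x$. The predictor of $x\in X$ is just $w_x$.

All witnesses of vertices in $C$ satisfy $\min\{\xi_y,\xi'_y\}<2\theta/\varepsilon^4$. With probability $1-o(1)$ there are at most $(\lg n)^4$ such $y$. In that case $C\setminus X$ has only $n^{o(1)}$ different predictors, and grouping by predictor gives property 1.

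Now fix $u$. Call $y$ *flat* if, for some $k$ within 1 of $d(u,y)$, the edges from $y$ to vertices $x$ with $d(u,x)\ne k$ have total $\lambda$-weight at most $\varepsilon^2$. Fix one such $k$ and call it the *centre* of $y$. The table of $u$ will contain $H$, and its extra bits record which members of $H$ are flat, and their centres.

If $x\in T_u$, we read $e_u(x)=d(u,x)$ from the table. Otherwise we apply the first of these rules that fits.

- (a) If $W'_x$ contains a flat vertex, then $e_u(x)$ is the centre of the first one, and $x$ is settled.
- (b) If $d(u,\cdot)$ takes two different values on $W_x$, then $e_u(x)=1+\min_{y\in W_x}d(u,y)$, and $x$ is settled.
- (c) Otherwise $e_u(x)=\min_{h\in\Pi_x}(d(u,h)+d(h,x))$, and $x$ is open.

Rule (b) always has error 0 or 1, and rule (c) never underestimates. Call $x\notin X$ *bad* for $u$ if, on applying these rules to $x$, one of the following happens.

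- Rule (a) applies and gives a value other than $d(u,x)$. Each flat $y$ has at most $\varepsilon^2$ weight on edges that disagree with its centre. So the expected number of such $x$ is at most $\varepsilon n$.
- Rule (c) applies and $x$ is not flat. The neighbours of $x$ take at most three values of $d(u,\cdot)$. The heaviest value has weight more than $\varepsilon^2/3$, and the others together have weight more than $\varepsilon^2$. The list $W_x$ misses one of these two groups with probability at most $2e^{-1/(3\varepsilon^2)}$.
- Rule (c) applies and has error more than 2. This is impossible for $x\in C\setminus X$. For $x\notin C$ and $u\notin B_x$, it has probability at most $e^{-\varepsilon R}$ by (1). There are only $O_\varepsilon(n)$ pairs with $u\in B_x$.

Let $T'_u$ consist of $H$, $X$, $u$ and the vertices bad for $u$. Then property 2 holds, and $\mathbf E\sum_u|T'_u|=O(\varepsilon n^2)$.

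Every open vertex is flat and has no flat vertex in its list $W'$. Let $f_x$ be the $\lambda$-weight of the edges from $x$ to flat vertices; it does not depend on the random choices. Then $\lambda(U_u)$ is at most the sum of $f_x$ over those $x$ for which $W'_x$ has no flat vertex. The expectation of this sum is at most $\sum_x f_xe^{-f_x/\varepsilon}\le\varepsilon n$.

By Markov's inequality, some choice satisfies all the required bounds at once. □

## 5 Sharing the remaining bit between two labels

### 5.1 Links on shortest paths

**Lemma 5.1.** *There are a set $H_1$ of $O(\varepsilon n)$ vertices and a set $Z$ of $O(\varepsilon n^2)$ pairs with the following property. If $\{u,v\}\notin Z$ and $J(u,v)\cap H_1=\emptyset$, then $d(u,v)<R$, and every $z\in J(u,v)\setminus\{u,v\}$ has $\{u,z\}\in Z$ or $\{z,v\}\in Z$.*

*Proof.* Choose $H_1$ at random with density $\varepsilon$. It misses a set of at least $R$ vertices with probability at most $e^{-1/\varepsilon}$. So we can fix $H_1$ of size $O(\varepsilon n)$ that meets $J(u,v)$ for all but $O(\varepsilon n^2)$ of the pairs with $|J(u,v)|\ge R$. Put the exceptions in $Z$.

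For each $i,j\ge1$ with $i+j<R$, form a tripartite graph on three copies of $V$. Join $u$ to $z$ if $d(u,z)=i$, and $z$ to $v$ if $d(z,v)=j$. Join $u$ to $v$ if $d(u,v)=i+j$ and $|J(u,v)|<R$.

In every triangle $z\in J(u,v)$, so there are at most $Rn^2$ triangles. By Lemma 2.3, deleting $\varepsilon n^2/R^2$ edges destroys them all. Add the corresponding pairs to $Z$. □

For $v\in L$, let $N_v$ consist of the vertices reached from $v$ by a path of at most $R$ edges inside $L$, possibly followed by one non-regular edge leaving $L$. For $v\notin L$, let $N_v=\{v\}$. By Lemma 3.1(2), $|N_v|=O_\varepsilon(n/\lg^3n)$. Put
$$T''_u=T'_u\cup H_1\cup N_u\cup\{z:\{u,z\}\in Z\}.$$

A pair $\{u,v\}$ is *resolved* if $T''_u\cap T''_v$ meets $J(u,v)$. Pairs in $Z$ are resolved. So an unresolved pair has $d(u,v)<R$, and each $z\in J(u,v)\setminus\{u,v\}$ lies in exactly one of $T''_u$ and $T''_v$.

For such a $z$, we call $(u,z)$ a *link* of $\{u,v\}$ if $z\in T''_v\cap(N_v\cup C)$. Links $(v,z)$ are defined symmetrically. In particular, every such $z$ that lies in $N_u\cup N_v\cup C$ gives a link.

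A pair of distinct vertices is *rich* if its weights sum to at least 1, and *poor* otherwise.

**Lemma 5.2.** *An unresolved poor pair has either a rich link, or links through two different vertices $z,z'$ with $w_z,w_{z'}\ge1/3$ and $w_z+w_{z'}\ge1$.*

*Proof.* Let the pair be $\{u,v\}$ with $w_v\le w_u$, and suppose that it has no rich link. Since $w_v<1/2$, we have $v\in L$. Fix a shortest path from $v$ to $u$. It leaves $L$, as otherwise $u\in N_v$ and the pair is resolved. Let $m$ be its first vertex outside $L$, and let $v'$ be the vertex before $m$. Then $v'\in N_v$ and $w_m\ge1/2$.

Suppose that $m=u$. The edge $v'u$ is regular, as otherwise $u\in N_v$. Hence $w_{v'}+w_u\ge1$, so $v'\ne v$ and $(u,v')$ is a rich link. This is a contradiction, so $m\ne u$.

The vertex $m$ lies in $C$ or in $N_v$, and so it gives a link. This link is poor, and $w_v\le w_u$, so $w_v+w_m<1$. If $v'm$ is regular, it follows that $v'\ne v$, and Lemma 3.1(3) shows that $v'$ and $m$ are the required vertices.

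Otherwise $m\in N_v$, and the link is $(u,m)$. It is poor, so $w_u<1/2$ and $u\in L$. Let $m'$ be the first vertex outside $L$ when the path is read from $u$, and let $u'$ be the vertex before it. As above, $m'$ gives a link. If $m'\ne m$, take $m$ and $m'$.

If $m'=m$, the edge $u'm$ is regular, as otherwise $m\in N_u\cap N_v$. Since $w_u+w_m<1$, we have $u'\ne u$. Take $u'$ and $m$. □

For each unresolved poor pair, fix one or two *chosen links* as in the lemma. Their ends are strictly closer together than the ends of the pair.

### 5.2 Random marks

We now draw two bits $M(u,v)$ and $M(v,u)$, called *marks*, for every pair with $1\le d(u,v)<R$. The event $M(u,v)=1$ will mean that the label of $u$ gives $d(u,v)$ with error at most one.

For any distinct $u,v$, define the *price*
$$t(u,v)=\begin{cases}w_v&\text{if the pair is poor,}\\ w_v/(w_u+w_v)&\text{if it is rich.}\end{cases}$$
Thus $1/5\le t(u,v)\le w_v$. The sum $s=t(u,v)+t(v,u)$ is at most 1, with equality for rich pairs. Put
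$$p(t)=1-2^{-t},\qquad \Phi(s)=\lg(1/p(s)),\qquad \mu=15/8 .$$
The *prior* of a mark of price $t$ is the distribution that equals 1 with probability $p(t)$.

Pairs are processed in order of increasing distance, each in one of two modes.

- In *forced* mode, the two marks are distributed as independent priors, conditioned on at least one of them being 1.
- In *free* mode, the two marks are independent. A mark of price $t$ equals 1 with probability $p(\mu t)$ if $t\ge1/3$, and with probability $p(t)$ otherwise.

A rich pair is always forced. A poor pair is forced if it is unresolved and the marks of all its chosen links are 0. All other pairs are free.

The two marks of a pair are drawn one after the other, in an order decided by an independent *order coin*. The *cost* of a mark is the divergence, from its prior, of its distribution given the order coin and everything drawn before it. Costs are at most $\lg(1/p(1/5))<3$.

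**Lemma 5.3.** *The bias of the order coin can be chosen, as a function of the two prices, so that in forced mode a mark of price $t$ has expected cost $(t/s)\Phi(s)$.*

*Proof.* The conditioning event has prior probability $p(s)$. By the chain rule, the two expected costs sum to $\Phi(s)$ in either order.

Suppose that the mark of price $t$ is drawn second. If the first mark is 1, the second has its prior distribution and costs nothing. The first is 0 with probability $2^{t-s}p(t)/p(s)$, and then the second costs $\lg(1/p(t))$. Its expected cost is therefore
$$\frac{2^{-s}}{p(s)}\;t\,\chi(p(t)),\qquad\text{where}\quad \chi(p)=\frac{\ln(1/p)/(1-p)}{\ln(1/(1-p))/p}.$$
The numerator of $\chi$ is $\sum_{i\ge0}(1-p)^i/(i+1)$ and its denominator is $\sum_{i\ge0}p^i/(i+1)$, so $\chi$ is decreasing. Since $\Phi(s)=2^{-s}s\,\chi(p(s))/p(s)$, the expected cost is at least $(t/s)\Phi(s)$.

Thus either mark pays at least its proportional share when drawn second, and hence at most that share when drawn first. Some mixture of the two orders gives equality. □

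One adjustment is needed to limit dependence. The *ancestors* of a pair are the pair itself and the ancestors of its chosen links. There are at most $2^R$ of them. Call a pair *popular* if, for some $u$, it is an ancestor of more than $\sqrt n$ pairs containing $u$. There are at most $2^Rn^{3/2}$ popular pairs.

For a popular pair we simply set both marks to 1. Let $T_u$ consist of $T''_u$ and all $z$ for which $\{u,z\}$ is popular. Then
$$\sum_u|T_u|=O(\varepsilon n^2). \tag{2}$$

**Lemma 5.4.** *Let $\{u,v\}$ be poor, and let $w=\max\{w_u,w_v\}$. The pair is forced with probability at most*
$$F(w)=\max\{2^{-\mu},\,2^w-1\}.$$

*Proof.* We bound the probability that a mark $M(y,z)$ is 0, given the marks of all earlier pairs. Let $t=t(y,z)$. For a popular pair the probability is 0.

For a rich pair the probability is
$$\frac{2^{-t}-1/2}{1/2}=2^{t(z,y)}-1\le2^{w_y}-1 .$$

For a poor pair with $w_z\ge1/3$, it is at most $2^{-\mu w_z}$. In free mode this is the definition. In forced mode the mark is 1 with probability $p(t)/p(s)\ge2p(t)\ge p(2t)\ge p(\mu t)$.

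If $\{u,v\}$ has a chosen rich link, the first bound applies with $y\in\{u,v\}$. Otherwise its two chosen links are different poor pairs. Both marks are then 0 with probability at most $2^{-\mu(w_z+w_{z'})}\le2^{-\mu}$. □

**Lemma 5.5.** *Every mark of a pair that is not popular has expected cost at most its price.*

*Proof.* For rich pairs this is Lemma 5.3, since $\Phi(1)=1$. Consider a poor pair, with larger weight $w<3/4$ and with $s\ge w+1/4$. The function $\Phi(s)/s$ is decreasing, and is at least 1 for $s\le1$.

If $w<1/3$, free mode costs nothing. The expected cost of a mark of price $t$ is then at most
$$t\cdot 2^{-\mu}\,\frac{\Phi(1/2)}{1/2}\le t\cdot0.273\cdot3.544<t .$$

Now let $w\ge1/3$. A bit that is 1 with probability $p(t)$ can be obtained by testing whether a Poisson variable of mean $t\ln2$ is positive. By data processing, the cost in free mode is at most the divergence between Poisson variables of means $\mu t\ln2$ and $t\ln2$. This equals $(\mu\ln\mu-\mu+1)t\le kt$, where $k=0.304$.

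By Lemmas 5.3 and 5.4, it suffices to prove that
$$F(w)\,\frac{\Phi(s)}s+(1-F(w))\,k\le1\qquad\text{for } s=w+1/4 .$$
Equivalently, we need $F(w)(\Phi(s)-ks)\le(1-k)s$.

Write $w=1/3+x$ and $s=7/12+x$, with $0\le x\le5/12$. Both $F$ and $\Phi$ are convex, and
$$F(1/3)\le0.273,\quad F(3/4)\le0.682,\quad \Phi(7/12)\le1.589,\quad \Phi(1)=1 .$$
Hence $F(w)\le0.273+x$ and $\Phi(s)\le1.589-1.41x$. It follows that
$$F(w)(\Phi(s)-ks)\le(0.273+x)(1.412-1.714x)\le0.386+0.945x-1.714x^2 .$$
On the other hand, $(1-k)s=0.406+0.696x$. The difference is at least $0.02-0.249x+1.714x^2$, which is positive because its discriminant is negative. □

**Lemma 5.6.** *Fix $u$ and a set $S\subseteq V\setminus T_u$ of vertices at distance less than $R$ from $u$. The total cost of the marks $M(u,x)$, $x\in S$, has variance $O_\varepsilon(n^{3/2})$.*

*Proof.* Drive the process by one independent random seed per pair. The cost of $M(u,x)$ is a function of the seeds of those ancestors of $\{u,x\}$ that are not popular. Each of these is an ancestor of at most $\sqrt n$ pairs containing $u$. So each cost is independent of all but $2^R\sqrt n$ of the others, and costs are bounded. □

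## 6 Obtaining labels of $n/4+o(n)$ bits

**Theorem 6.1.** *There is a 1-additive distance labeling scheme for unweighted, undirected graphs on $n$ vertices with labels of at most $n/4+o(n)$ bits.*

*Proof.* We first let the encoder and decoder share randomness, and allow a few labels to be long. We remove both assumptions at the end. Number the vertices by Lemma 2.2, using the buckets of Lemma 4.1. Estimates and open sets refer to the final sets $T_u$.

*Storing the marks.* We draw the marks in rounds $(j,i)$, for $1\le j<R$ and $i\in\{1,2\}$. Round $(j,i)$ draws the $i$-th mark of every pair at distance $j$. Given the earlier rounds, the marks within a round are independent.

Every pair has an order coin, whatever its distance. The coin is a shared uniform number compared with the bias of Lemma 5.3. So it can be evaluated from the numbers and weights of the two vertices.

In round $(j,i)$, each vertex $u$ obtains a vector in $[0,1]^n$ with one coordinate for each vertex. Coordinate $x$ is *active* if $x$ is open for $u$, $e_u(x)=j+2$, and the order coin puts $(u,x)$ in position $i$. Put $p=p(t(u,x))$. The coordinates are independent, with the following distributions.

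- An inactive coordinate is uniform on $[0,1]$. Its divergence from uniform is 0.
- An active coordinate with $d(u,x)>j$ is uniform on $[p,1]$. Its divergence is $t(u,x)$.
- An active coordinate with $d(u,x)=j$ lies in $[0,p)$ with the current conditional probability of $M(u,x)=1$. It is uniform within each of $[0,p)$ and $[p,1]$. We read the mark $M(u,x)$ off this coordinate. Its divergence is the cost of the mark.

Marks that are not read off a coordinate are drawn privately by the encoder.

All these densities are at most 8. Cut each vector into blocks of at most $b=\lceil\lg n\rceil$ coordinates. Generate each block by Lemma 2.4, from a fresh shared sequence of points, and keep its index. The lemma is exact, so the marks and their costs have the joint distribution of Section 5.2.

*The labels.* The label of $u$ contains:

1. $n$ and the number of $u$;
2. the table of $u$ on $T_u$, with the extra bits of Lemma 4.1;
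3. the list $N_u$, with the predictor of each member;
4. the interval and predictor of each bucket;
5. the indices of all the blocks of $u$, concatenated, with the prefix sums of their lengths.

*Decoding.* From the label of $u$, a vertex $z$ and its predictor, we compute a value $\hat d_u(z)$. It is $e_u(z)-1$ if $z$ has an active coordinate for $u$ and that coordinate lies in $[0,p)$. Otherwise it is $e_u(z)$. Each $z$ is active in at most one round, and that round can be computed from these data.

An active coordinate lies in $[0,p)$ only if $e_u(z)=d(u,z)+2$. Therefore
$$\hat d_u(z)\ge d(u,z)\ \text{ always},\qquad \hat d_u(z)\le d(u,z)+1\ \text{ if }M(u,z)=1. \tag{3}$$
For the second statement, either $e_u(z)\le d(u,z)+1$ already, or $z$ is open and the mark was read off its coordinate.

Given the labels of distinct vertices $u$ and $v$, return the minimum of:

- $d(u,z)+d(z,v)$ over $z\in T_u\cap T_v$;
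- $\hat d_u(z)+d(z,v)$ over those $z\in T_v$ that lie in $N_v$ or in a bucket;
- the same quantities with $u$ and $v$ exchanged.

The required predictors are in parts 3 and 4 of the labels. By (3), the answer is at least $d(u,v)$.

The answer is exact for resolved pairs and for popular pairs. For any other pair, either one of its own marks is 1, or a chosen link has mark 1. If $M(u,v)=1$, take $z=v$. If a link $(u,z)$ has mark 1, then $z\in T_v\cap(N_v\cup C)$. Also $z\notin X$, because the pair is unresolved. So $z$ is included in the minimum. The other cases are symmetric, and in each of them (3) gives an answer of at most $d(u,v)+1$.

*Space.* Parts 1, 3 and 4 take $o(n)$ bits. Let $K_u$ be the sum of $\lg I$ over the blocks of $u$.

By Lemma 5.5, the divergences of these blocks have expected sum at most $\sum_{x\in U_u}w_x$. By Lemma 5.6, the sum has standard deviation $o(n)$. There are $O(Rn/b)$ blocks, so the excess terms in Lemma 2.4 have expected sum $O(Rn/b^{1/3})=o(n)$. Hence
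$$\mathbf E\Big(K_u-\sum_{x\in U_u}w_x\Big)^+=o(n).$$
By Markov's inequality, with probability at least $1/2$, all but $\varepsilon n$ vertices $u$ satisfy $K_u\le\sum_{x\in U_u}w_x+\varepsilon n$.

By (2) and Lemma 4.1(3), all but $O(\sqrt\varepsilon\,n)$ vertices also satisfy $|T_u|\le\sqrt\varepsilon\,n$ and $\lambda(U_u)\le\sqrt\varepsilon\,n$. Call a vertex *good* if it satisfies all three bounds.

For a good vertex, Lemma 3.1(5) gives $K_u\le n/4+O(\sqrt\varepsilon\,n)$. Rounding up the index lengths, and storing their prefix sums by Lemma 2.1, adds $o(n)$ bits. Part 2 takes $O(\sqrt\varepsilon\lg(1/\varepsilon)\,n)$ bits by Lemma 2.2.

Let $Y$ be the set of vertices that are not good, so $|Y|=O(\sqrt\varepsilon\,n)$. Add to every label its table on $Y$, and delete parts 2–5 from the labels of the vertices in $Y$. A query with an end in $Y$ is answered exactly from the new tables. Other queries do not use the deleted parts. Every label now has at most
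$$\big(\tfrac14+O(\sqrt\varepsilon\lg(1/\varepsilon))\big)\,n$$
bits.

*Removing the shared randomness.* We argue as in Newman [12]. For each graph, labels of this length exist with probability at least $1/2$ over the shared randomness. Draw $n^2$ independent copies of it. There are fewer than $2^{n^2}$ graphs, so some fixed list of copies contains a suitable one for every graph. Each label names that copy in $O(\lg n)$ bits. The decoder is then a fixed function of the two labels.

Finally, let $\varepsilon$ tend to 0 sufficiently slowly with $n$. If the graph is disconnected, label its components separately and add a component number to each label. □

## 7 Applications

**Corollary 7.1.** *There is an exact distance labeling scheme for bipartite graphs on $n$ vertices with labels of $n/4+o(n)$ bits.*

*Proof.* Add to each label the side of the bipartition that contains the vertex. Two labels then give the parity of the distance, and exactly one of the two values allowed by Theorem 6.1 has that parity. □

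A scheme has *stretch* $\sigma$ if its answer lies between $d(u,v)$ and $\sigma\,d(u,v)$.

**Corollary 7.2.** *There is a distance labeling scheme with stretch 2 for graphs on $n$ vertices with labels of $n/4+o(n)$ bits.*

*Proof.* The labels identify the vertices, so we can return 0 when $u=v$. Otherwise $d(u,v)+1\le2d(u,v)$. □

Concatenating the labels gives the following.

**Corollary 7.3.** *A graph on $n$ vertices can be represented in $n^2/4+o(n^2)$ bits so that every distance can be recovered with additive error at most one.*

## 8 Optimality considerations

The following argument is standard; see [2].

**Proposition 8.1.** *Any distance labeling scheme for bipartite graphs with stretch less than 3 has a label of at least $n/4-2$ bits. Any representation of such graphs with that stretch needs at least $\lfloor n^2/4\rfloor-1$ bits in the worst case.*

*Proof.* Fix sides of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Two vertices on opposite sides are adjacent or at distance at least 3. So the answers determine the graph, and there are $2^{\lfloor n^2/4\rfloor}$ graphs. There are fewer than $2^{\ell+1}$ strings of length at most $\ell$. This gives the second claim, and for labels it gives $n(\ell+1)\ge\lfloor n^2/4\rfloor$. □

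Exact and 1-additive schemes have stretch at most 2. So the leading terms in Theorem 6.1 and Corollaries 7.1–7.3 are optimal, and the optimal label length is $n/4+o(n)$ for every stretch in $[2,3)$.

## 9 Conclusions

We have shown that the optimal length of 1-additive distance labels for general graphs is $n/4+o(n)$ bits. The same bound is optimal for exact distance labels in bipartite graphs. This closes the factor-two gap left in [2] for both problems.

We have considered only the length of the labels. The decoder depends on tables whose existence is proved probabilistically. The $o(n)$ term is only slightly sublinear, because of the triangle removal lemma.

Some open problems remain.

1. Can labels of $n/4+o(n)$ bits be constructed and decoded in polynomial time?
2. Can the lower-order term be reduced to $O(n/\lg n)$?
3. Do all graphs with $o(n^2)$ edges have 1-additive labels of $o(n)$ bits?
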